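\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\ev}{\mathrm{ev}}
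\newcommand{\Ahat}{\widehat{A}}
\newcommand{\limone}{\varprojlim\nolimits^1}

\title[Homotopy coherent circle actions on 4-manifolds]{The Atiyah--Hirzebruch theorem for homotopy coherent circle actions on 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study homotopy coherent circle actions on closed 4-manifolds, that is, smooth fiber bundles over $\CP^\infty$. If the fiber is spin and has non-zero signature, we prove that all tautological classes of positive degree vanish. If it is also simply connected, the bundle is fiber homotopy trivial over every $\CP^N$. The proof combines a $2$-adic fixed-point formula, which requires no actual fixed points, with Seiberg--Witten theory for families. The restriction to finite skeleta is necessary: the K3 surface has uncountably many essential homotopy coherent circle actions. These results answer a question of Kang, Park and Taniguchi.
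\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a closed connected oriented smooth 4-manifold with signature $\sigma(X)$. If $X$ is spin and carries a non-trivial smooth circle action, then $\sigma(X)=0$. This is the four-dimensional case of the vanishing theorem of Atiyah and Hirzebruch \cite{AH}. The Dirac operator has index $-\sigma(X)/8$, and the fixed-point formula expresses its equivariant index as a rational function that vanishes at $0$ and $\infty$. Being a character, this function has no other poles, so it is zero.

The Borel construction turns a circle action into a smooth $X$-bundle $\pi\colon E\to \CP^\infty$, or equivalently a map $BS^1\to B\Diff(X)$. An arbitrary map of this kind is called a \emph{homotopy coherent circle action}. Its basic invariants are the \emph{tautological classes}
\[ \kappa_c=\pi_*c(T)\in H^*(\CP^\infty;\bQ)=\bQ[u], \]
where $T$ is the vertical tangent bundle and $c$ is a polynomial in the Euler class $e$ and the Pontryagin class $p_1$. For a genuine action with isolated fixed points and weights $(a_i,b_i)$, for example, $\kappa_{ep_1}=\sum_i(a_i^2+b_i^2)u^2$.

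Homotopy coherent actions need not come from genuine ones. Reinhold \cite{Rei} showed this for $SU(2)$, and examples for finite groups were found recently by Krannich and Randal-Williams \cite{KRW}, Kang, Park and Taniguchi \cite{KPT}, and Lin and Sha \cite{LS}. In \cite{KPT} the authors ask whether a closed spin 4-manifold of non-zero signature, despite the Atiyah--Hirzebruch theorem, can have a non-trivial homotopy coherent circle action.

The classical argument meets two obstacles here. There is no fixed-point set on which to localize. Moreover the index is no longer known to be a character: it is only an element of $K(\CP^\infty)=\bZ[[t-1]]$. This ring contains rational functions such as $(1-t+t^2)^{-1}$, which vanish at infinity without being zero.

Our main result is that the vanishing theorem holds nevertheless.

\begin{theorem}\label{t:main}
Let $X$ be a closed connected spin 4-manifold with $\sigma(X)\neq 0$, and let $\pi\colon E\to\CP^\infty$ be a smooth $X$-bundle. Then there is a splitting $H^2(E;\bQ)=H\oplus \bQ u$ such that $\pi_*x=0$ for every homogeneous element $x$ of degree greater than $4$ in the subalgebra generated by $H$, $p_1(T)$ and $e(T)$. In particular all tautological classes of positive degree vanish.
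\end{theorem}

There is no hypothesis on the fundamental group. For a simply connected fiber the conclusion can be promoted to a statement about homotopy types.

\begin{theorem}\label{t:sc}
Suppose in addition that $X$ is simply connected. Then $H^*(E;\bZ)\simeq H^*(X;\bZ)[u]$ as $\bZ[u]$-algebras, and the restriction of $E$ to $\CP^N$ is fiber homotopy trivial for every $N$.
\end{theorem}

One cannot replace $\CP^N$ by $\CP^\infty$ in this statement.

\begin{theorem}\label{t:phantom}
Let $X$ be a closed simply connected 4-manifold with $b_2(X)\ge 4$ that contains two smoothly embedded spheres of square $-2$ with intersection number $\pm1$, for instance the K3 surface. Then there are uncountably many smooth $X$-bundles over $\CP^\infty$, no two of them fiber homotopy equivalent, each of which is smoothly trivial over every $\CP^N$.
\end{theorem}

Thus a spin 4-manifold of non-zero signature can have a coherent circle action whose classifying map is not null-homotopic. But no such action is detected by tautological classes, and in the simply connected case the underlying fibration is always classified by a phantom map.

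To prove Theorem \ref{t:main} we replace the fixed-point set by a finite-dimensional algebra built from $H^*(E)$, and show that its local factors carry integer weights. This yields a fixed-point formula for the index as an analytic function on the $2$-adic open unit disc. We evaluate the formula at the first root of unity of $2$-power order that detects the weights. At that point the bundle behaves like a homologically trivial involution, either with isolated fixed points or of odd type. The signature operator excludes the first case, and Baraglia's families version \cite{Bar} of Furuta's theorem \cite{Fur} excludes the second.

Several of these ideas have antecedents for genuine actions. Reading off fixed-point data from equivariant cohomology goes back to Borel and Hsiang (cf.\ \cite{Hsi}), and our use of Steenrod operations is modelled on an argument of Serre \cite{Ser}. The division into two cases follows the work of Matumoto \cite{Mat} and Ruberman \cite{Rub} on homologically trivial involutions. Bryan \cite{Bry} applied Furuta's method to actions of cyclic $2$-groups. Theorem \ref{t:sc} also uses the theorems of Miller \cite{Mil} and Lannes \cite{Lan}. Theorem \ref{t:phantom} is based on Gray's phantom maps $\CP^\infty\to S^3$ \cite{Gra} and on the well-known families attached to $(-2)$-spheres (cf.\ \cite{Bar2,Lin}).

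The article is organized as follows. In Section \ref{s:weights} we construct the fixed-point algebra and its weights. Section \ref{s:formula} contains the fixed-point formula, together with a substitute for the fact that an isometry fixing an open set is the identity. Theorem \ref{t:main} is proved in Section \ref{s:vanishing}. In Section \ref{s:extensions} we treat compact connected Lie groups and prove Theorem \ref{t:sc}. The examples of Theorem \ref{t:phantom} are constructed in Section \ref{s:examples}.

\bigskip

\noindent\textbf{Notation.} We write $B=\CP^\infty$. The class $u$ generates $H^2(B;\bZ)$, $t$ is the line bundle with $c_1(t)=u$, and $q=t-1$. Thus $K(\CP^N)=\bZ[q]/(q^{N+1})$. We identify a power series in $q$ with its Chern character by setting $t=e^u$. The symbol $H^{\ev}$ denotes the direct sum of the even cohomology groups, and $\kk$ is an algebraic closure of $\bQ_2$.

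\section{Weights of a bundle over $\CP^\infty$}\label{s:weights}
In this section we attach to a smooth bundle over $B$ a finite set of `fixed components', each with integer weights.

\subsection{Background}
Let $F\to B$ be a fiber bundle whose fiber $Z$ is a closed manifold. The pullback of $S^\infty\to B$ is a circle bundle over $F$ with Euler class $u$, and its total space is homotopy equivalent to $Z$. For any coefficient ring, the Gysin sequence gives injections
\begin{equation}\label{e:gysin}
H^k(F)/uH^{k-2}(F)\hookrightarrow H^k(Z).
\end{equation}
In particular $H^{\ev}(F;\bZ)$ is a finitely generated $\bZ[u]$-module.

\begin{lemma}\label{l:integer}
Let $\varphi$ be a ring homomorphism from $H^{\ev}(F;\bZ)$ to a field of characteristic zero, with $\varphi(u)=1$. Then $\varphi(x)\in\bZ$ for all $x\in H^2(F;\bZ)$.
\end{lemma}
\begin{proof}
The image $\Lambda$ of $\varphi$ is finitely generated as an abelian group, so $\lambda=\varphi(x)$ is an algebraic integer. Since $x$ is integral over $\bZ[u]$, it satisfies a homogeneous equation $f(x,u)=0$ with integer coefficients, monic in the first variable.

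Let $\mathfrak p\subset\Lambda$ be a maximal ideal of residue characteristic $p$. Apply the total Steenrod power (the total square if $p=2$) to the equation. This shows that the integral class $f(x+x^p,u+u^p)$ vanishes modulo $p$, hence is divisible by $p$. There is a ring homomorphism $H^{\ev}(F;\bZ)\to(\Lambda/\mathfrak p)[v]$ sending $y\in H^{2k}$ to $\varphi(y)v^k$. Applying it gives
\[ f(\lambda v+\lambda^pv^p,\;v+v^p)=0. \]
Thus the rational function $(\lambda+\lambda^pv^{p-1})/(1+v^{p-1})$ is a root of the monic polynomial $f(\,\cdot\,,1)$. It is therefore constant, which means that $\lambda^p\equiv\lambda \bmod \mathfrak p$.

It follows that every residue field of $\bZ[\lambda]$ at a maximal ideal is a prime field. So the minimal polynomial of $\lambda$ is a product of linear factors modulo every prime. By the Chebotarev density theorem it has degree one.
\end{proof}

\subsection{The fixed-point algebra}\label{s:algebra}
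From here until the end of Section \ref{s:vanishing}, $\pi\colon E\to B$ is as in Theorem \ref{t:main}. The class $w_2(T)$ restricts to zero on the fiber, so by \eqref{e:gysin} it is a multiple of $u$. It therefore vanishes after pulling back $E$ along the self-map of $B$ with $u\mapsto 2u$. This pullback does not change the rational cohomology of $E$ or the conclusion of Theorem \ref{t:main}. So we may assume that $T$ is spin. Let $S^\pm$ be its spinor bundles, which have structure group $SU(2)$.

The algebra $H^{\ev}(E;\kk)/(u-1)$ is finite-dimensional and commutative. It has a linear functional $\int$ determined by
\[ \pi_*x=\Big(\int x\Big)u^{k-2},\qquad x\in H^{2k}(E;\kk). \]

\begin{definition}
The \emph{fixed-point algebra} $A$ is the quotient of $H^{\ev}(E;\kk)/(u-1)$ by the radical of the bilinear form $(x,y)\mapsto\int xy$.
\end{definition}

Since $\int p_1(T)=3\sigma(X)\ne0$, the algebra $A$ is not zero. We record two consequences of \eqref{e:gysin}:
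\begin{equation}\label{e:H4}
H^4(E;\kk)\to A \text{ is surjective},\qquad \dim H^4(E;\kk)/uH^2(E;\kk)=1.
\end{equation}
Write $A=\prod_{i\in I}A_i$ as a product of local algebras, and let $\int_i$ be the restriction of $\int$ to $A_i$. The elements of $I$ play the role of fixed components.

Let $F=\mathbb P(S^+)\times_E\mathbb P(S^-)$. Over $F$ the bundle $S^\pm$ splits, with Chern roots $y_\pm$ and $-y_\pm$, and
\[ H^{\ev}(F)=H^{\ev}(E)[y_+,y_-]\big/\big(y_+^2+c_2(S^+),\,y_-^2+c_2(S^-)\big). \]
Put $\alpha=y_++y_-$ and $\beta=y_+-y_-$. Then $p_1(T)=\alpha^2+\beta^2$, $e(T)=\alpha\beta$, and
\begin{equation}\label{e:Ahat}
\Ahat(T)=e^{-y_+}\Td(\alpha)\Td(\beta),\qquad \Td(x)=\frac{x}{1-e^{-x}}.
\end{equation}

For each $i$ choose a local factor $A_i'$ of $A_i\otimes_{H^{\ev}(E)}H^{\ev}(F)$. It is a non-zero free $A_i$-module, so it contains $A_i$. Extend $\int_i$ to a $\kk$-linear functional on $A_i'$ in any way. Apply Lemma \ref{l:integer} to the residue map $A_i'\to\kk$. It shows that the image of $x\in H^2(F;\bZ)$ in $A_i'$ has the form
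\[ x=w_i(x)+(\text{nilpotent}),\qquad w_i(x)\in\bZ. \]
We call $w_i(x)$ the \emph{weight} of $x$ at $i$. It is additive in $x$, and $w_i(u)=1$. We abbreviate $w_i^\pm=w_i(y_\pm)$.

\section{A fixed-point formula on the $2$-adic disc}\label{s:formula}
We now express the index of a twisted Dirac family as a sum of contributions from the elements of $I$.

\subsection{The formula}
Let $R$ be the $\kk$-algebra of polynomials in $S^+$, $S^-$ and the complex line bundles on $E$. If $\xi\in R$ has integer coefficients, then the fiberwise Dirac operator twisted by $\xi$ has an index in $K(\CP^N)$ for each $N$. By the families index theorem \cite{AS}, these indices define an element
\begin{equation}\label{e:index}
\ind(\xi)=\pi_*\big(\Ahat(T)\ch(\xi)\big)\in\bZ[[q]].
\end{equation}
Extend $\ind$ to $R$ by linearity. Each $\ind(\xi)$ has bounded coefficients, so it is an analytic function on the disc
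\[ \bD=\{t\in\kk \mid |t-1|_2<1\}. \]
This disc contains all roots of unity of $2$-power order. The function $\log t$ is analytic on $\bD$, and $\log(\zeta t)=\log t$ for each such root $\zeta$.

Fix $i\in I$. Let $x\in H^2(F;\bZ)$ have image $n+\nu$ in $A_i'$, with $n=w_i(x)$. Define $A_i'$-valued functions on $\bD$ by
\[ t^x=t^n\exp(\nu\log t),\qquad
\Td(x;t)=\begin{cases} x\log t/(1-t^{-x}) & \text{ if } n\ne0,\\ \Td(\nu\log t) & \text{ if } n=0.\end{cases} \]
Since $\nu$ is nilpotent, both are polynomials in $\log t$ whose coefficients are rational functions of $t$. For $\xi\in R$, let $\xi_i(t)$ be the result of substituting $t^{c_1(L)}$ for each line bundle $L$, and $t^{y_\pm}+t^{-y_\pm}$ for $S^\pm$.

\begin{proposition}\label{p:formula}
For every $\xi\in R$ there is an equality of meromorphic functions on $\bD$:
\begin{equation}\label{e:formula}
\ind(\xi)(t)=\frac{1}{(\log t)^2}\sum_{i\in I}\int_i t^{-y_+}\Td(\alpha;t)\Td(\beta;t)\,\xi_i(t).
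\end{equation}
\end{proposition}
\begin{proof}
Expand the right hand side at $t=1$ in the variable $u=\log t$. Then $t^x$ becomes $e^{ux}$ and $\Td(x;t)$ becomes $\Td(ux)$. By \eqref{e:Ahat}, the result is $\sum_k u^{k-2}\int c_k$, where $c_k$ is the component of degree $2k$ of $\Ahat(T)\ch(\xi)$. This is \eqref{e:index}. After multiplication by $(\log t)^2$ and a suitable polynomial in $t$, both sides of \eqref{e:formula} are power series in $q$ that converge on $\bD$. They have the same coefficients, so they agree on $\bD$.
\end{proof}

Let $\zeta$ be a root of unity of $2$-power order. Near $\zeta$ we use the coordinate $h$ given by $t=\zeta e^h$, so that $\log t=h$. For $x$ of weight $n$,
\begin{equation}\label{e:local}
t^x=\zeta^ne^{hx},\qquad
\Td(x;t)=\begin{cases}\Td(hx) & \text{ if } \zeta^n=1,\\ O(h) & \text{ if } \zeta^n\ne1.\end{cases}
\end{equation}
In particular every integrand in \eqref{e:formula} is regular at $h=0$, and $\xi\mapsto\xi_i(\zeta)$ is an algebra homomorphism $R\to\kk$.

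\subsection{Connectedness}
We say that $\zeta$ \emph{acts trivially at} $i$ if $\zeta^{w_i(\alpha)}=\zeta^{w_i(\beta)}=1$. Equivalently, $\zeta^{w_i^+}=\zeta^{w_i^-}\in\{\pm1\}$. For a genuine action this would force $\zeta$ to act trivially on all of $X$. The next result is what remains of that fact.

\begin{proposition}\label{p:connected}
Suppose that $\zeta$ acts trivially at some $i_0\in I$. Then for every $\xi\in R$ the value $\xi_i(\zeta)$ is independent of $i$.
\end{proposition}
\begin{proof}
Let $I_0$ be the set of $i$ such that $\xi_i(\zeta)=\xi_{i_0}(\zeta)$ for all $\xi\in R$. Let $1_0\in A$ be the sum of the units of the factors $A_i$, $i\in I_0$. Taking $\xi=S^\pm$ shows that $\zeta^{w_i^+}=\zeta^{w_i^-}=\epsilon$ for all $i\in I_0$, with a fixed sign $\epsilon$. For these $i$, equations \eqref{e:Ahat} and \eqref{e:local} give
\[ t^{-y_+}\Td(\alpha;t)\Td(\beta;t)=\epsilon+O(h^2). \]

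By the Chinese remainder theorem there is $\eta\in R$ with $\eta_i(\zeta)=1$ for $i\in I_0$ and $\eta_i(\zeta)=0$ otherwise. After replacing $\eta$ by $3\eta^2-2\eta^3$, we have $\eta_i=1+O(h^2)$ for $i\in I_0$ and $\eta_i=O(h^2)$ otherwise. Let $L$ be a line bundle on $E$ and put $l=c_1(L)$. Then \eqref{e:formula} reads
\[ \ind(\eta L)(\zeta e^h)=\frac{\epsilon\,\zeta^{w_{i_0}(l)}}{h^2}\Big(\int 1_0+h\int 1_0\,l\Big)+O(1). \]
The left hand side is regular at $h=0$. Therefore $\int1_0\,l=0$ for all $l\in H^2(E;\bZ)$.

Consequently the functional $x\mapsto\int1_0x$ on $H^4(E;\kk)$ vanishes on $uH^2(E;\kk)$. So does the non-zero functional $\int$. By \eqref{e:H4} there is a scalar $c$ such that $\int1_0x=c\int x$ for all $x\in A$. The form on $A$ is non-degenerate, so $1_0=c$. Since $1_0$ is a non-zero idempotent, $1_0=1$ and $I_0=I$.
\end{proof}

\section{The vanishing theorem}\label{s:vanishing}
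In this section we show that the weights $w_i^\pm$ are all zero, and deduce Theorem \ref{t:main}. Let $D=\ind(1)\in\bZ[[q]]$ be the index of the untwisted Dirac family. Its value at $t=1$ is $d=-\sigma(X)/8$.

\subsection{A constraint from the monopole map}
For a complex vector bundle $V$ on $\CP^N$ let $\Theta(V)=\wedge^*\psi^2(V)$, where $\psi^2$ is the Adams operation. This is the multiplicative operation with $\Theta(L)=1+L^2$ for line bundles. It extends to a homomorphism from the additive group $K(\CP^N)$ to the units of $\bQ[q]/(q^{N+1})$.

We use the following theorem of Baraglia \cite[Theorem 1.3]{Bar}; see \cite[\S7]{Bar} for the case $b_1(X)>0$. For a spin family of closed 4-manifolds over a compact manifold, the Dirac index can be written as $[V]-[V']$ in such a way that
\[ \wedge^*H^+_{\bC}\otimes\wedge^*\psi^2(V')=\theta\cdot\wedge^*\psi^2(V) \]
for some integral K-theory class $\theta$. Here $H^+$ is the bundle of self-dual harmonic 2-forms.

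Over $\CP^N$ the bundle $H^+$ is trivial, since it is a maximal positive subbundle of the trivial bundle with fiber $H^2(X;\bR)$. Writing $b^+$ for its rank, we obtain
\begin{equation}\label{e:furuta}
2^{b^+}\Theta(D)^{-1}\in\bZ[q]/(q^{N+1})\qquad\text{for all } N.
\end{equation}

\begin{proposition}\label{p:odd}
Let $\zeta$ be a root of unity of order $m=2^{s+1}$, $s\ge0$. Then the identity $D(\zeta t)=-D(t)$ does not hold on $\bD$.
\end{proposition}
\begin{proof}
Suppose that it does. Reversing the orientation of the fibers changes the sign of $D$, so we may assume $d>0$. Put $z=t^{m/2}$ and $v=t^m$. Then $z^{-1}D$ is invariant under $t\mapsto\zeta t$.

By Weierstrass division, $\bZ_2[[q]]$ is a free $\bZ_2[[v-1]]$-module with basis $1,t,\dots,t^{m-1}$. The invariance therefore implies $z^{-1}D=G(v-1)$ for a power series $G$ with coefficients in $\bZ_2$. Since $v-1=mq+O(q^2)$, these coefficients also lie in $\bZ[\frac12]$, so they are integers. Truncating $G$, we find for each $N$ a finite sum
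\[ D\equiv\sum_{k>0\text{ odd}}d_kz^k \mod q^{N+1},\qquad d_k\in\bZ,\quad \sum_k d_k=d. \]
Hence in $\bQ[q]/(q^{N+1})$,
\[ \Theta(D)=\prod_k(1+v^k)^{d_k}=(1+v)^d\prod_k\Big(\frac{1+v^k}{1+v}\Big)^{d_k}. \]
For odd $k$, the quotient $(1+v^k)/(1+v)$ is an integer polynomial in $t$ with value $1$ at $t=1$. It is thus a unit in $\bZ[[q]]$.

Now \eqref{e:furuta} shows that $2^{b^+}(1+v)^{-d}$ has integer coefficients modulo every power of $q$. In other words
\[ 2^{b^+}=(1+t^m)^d\,\Phi(t),\qquad \Phi\in\bZ[[q]]. \]
Evaluating at a root of unity of order $2m$, which lies in $\bD$, gives $2^{b^+}=0$. This is a contradiction.
\end{proof}

\subsection{Vanishing of the weights}
\begin{proposition}\label{p:weights}
We have $w_i^+=w_i^-=0$ for all $i\in I$. For $l\in H^2(E;\bZ)$ the weight $w_i(l)$ is independent of $i$.
\end{proposition}
\begin{proof}
Suppose that the $w_i^\pm$ are not all zero. Let $2^s$ be the largest power of $2$ that divides all of them, and let $\zeta$ have order $2^{s+1}$. Each of the numbers $\zeta^{w_i^\pm}$ equals $\pm1$, and at least one equals $-1$. There are two cases.

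\emph{Case 1: there is no $i$ at which $\zeta$ acts trivially.} Then for every $i$ we have $\zeta^{w_i^+}=-\zeta^{w_i^-}$, and so $\zeta^{w_i(\alpha)}=\zeta^{w_i(\beta)}=-1$. Take $\xi=S^++S^-$. The corresponding family is the signature operator. Its index is the difference of the bundles of self-dual and anti-self-dual harmonic 2-forms \cite{Ati}. Both are trivial, so $\ind(\xi)$ is the constant $\sigma(X)$.

On the other hand, \eqref{e:local} gives $\Td(\alpha;t)\Td(\beta;t)=O(h^2)$ and $\xi_i=O(h)$ for every $i$. By \eqref{e:formula}, $\ind(\xi)$ vanishes at $\zeta$. This contradicts $\sigma(X)\ne0$.

\emph{Case 2: $\zeta$ acts trivially at some $i$.} By Proposition \ref{p:connected}, applied to $S^+$ and $S^-$, all the signs $\zeta^{w_i^\pm}$ are equal. Hence all are $-1$. Under $t\mapsto\zeta t$ the functions $\log t$, $t^\alpha$ and $t^\beta$ are then unchanged, while $t^{-y_+}$ changes sign. Formula \eqref{e:formula} with $\xi=1$ gives $D(\zeta t)=-D(t)$. This contradicts Proposition \ref{p:odd}.

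Thus all $w_i^\pm$ vanish, and every root of unity $\zeta$ of $2$-power order acts trivially at every $i$. Proposition \ref{p:connected}, applied to a line bundle, shows that $\zeta^{w_i(l)}$ is independent of $i$. Since $\zeta$ is arbitrary, so is $w_i(l)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $H_\bZ\subset H^2(E;\bZ)$ be the kernel of the common weight homomorphism, and let $H$ be its rational span. Since $u$ has weight $1$, the subspace $H$ is a complement to $\bQ u$.

Let $\xi$ be an integer polynomial in $S^\pm$ and in line bundles with first Chern class in $H_\bZ$. All the weights that occur in \eqref{e:formula} are zero, so $\ind(\xi)$ is a Laurent polynomial in $\log t$. Being regular at $t=1$, it is a polynomial in $\log t$. It therefore takes the same value at all roots of unity of $2$-power order. By the Weierstrass preparation theorem, a non-zero element of $\bZ_2[[q]]$ has only finitely many zeros in $\bD$. Hence $\ind(\xi)$ is constant.

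Now consider a monomial
\[ x=l_1\cdots l_r\,c_2(S^+)^a\,c_2(S^-)^b,\qquad l_j=c_1(L_j)\in H_\bZ, \]
of degree greater than $4$. Take
\[ \xi=(L_1-1)\cdots(L_r-1)(2-S^+)^a(2-S^-)^b. \]
Then $\Ahat(T)\ch(\xi)$ equals $x$ plus terms of higher degree. So $\pi_*x$ is a homogeneous component of positive degree of the constant $\ind(\xi)$, and it vanishes. Finally, $p_1(T)$ and $e(T)$ are linear combinations of $c_2(S^+)$ and $c_2(S^-)$.
\end{proof}

\section{Consequences of the vanishing theorem}\label{s:extensions}
We first draw two immediate conclusions, and then determine the underlying fibration when the fiber is simply connected.

\subsection{Other groups, and homeomorphism types}
\begin{corollary}
Let $G$ be a compact connected Lie group, and let $X$ be a closed connected spin 4-manifold with $\sigma(X)\ne0$. Then the tautological classes of positive degree of every smooth $X$-bundle over $BG$ vanish.
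\end{corollary}
\begin{proof}
A non-zero homogeneous element of $H^*(BG;\bQ)$ is a non-zero polynomial on the Lie algebra of a maximal torus. It is non-zero at some lattice point, so it is detected by some homomorphism $S^1\to G$. Apply Theorem \ref{t:main}.
\end{proof}

\begin{corollary}
Suppose that a closed simply connected 4-manifold $X$ has a homotopy coherent circle action with a non-zero tautological class of positive degree. Then $X$ is homeomorphic to $S^4$ or to a connected sum of copies of $\CP^2$, $\overline{\CP}{}^2$ and $S^2\times S^2$.
\end{corollary}
\begin{proof}
If the intersection form is even, then $X$ is spin, so the signature is zero and the form is a sum of hyperbolic planes. If the form is odd, it is diagonalizable by Donaldson's theorem and the classification of indefinite forms. Freedman's theorem completes the proof.
\end{proof}

This is the list that Fintushel obtained for genuine actions \cite{Fin}.

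\subsection{Simply connected fibers}\label{s:fibration}
For the rest of the article $X$ is simply connected. Let $\Gamma$ be the identity component of $\Map(X,X)$, and put $Y=B\Gamma$. This is the universal cover of the classifying space for fibrations with fiber $X$. It has finitely generated homotopy groups. A hat denotes $p$-completion, and $C_p$ is the cyclic group of order $p$. We shall need three standard results.

\begin{enumerate}[(a)]
\item (Miller \cite{Mil}.) For a finite $p$-group $P$, the pointed mapping spaces $\Map_*(BP,X)$ and $\Map_*(BP,\widehat X)$ are weakly contractible. By adjunction the same holds with $\Gamma$ in place of $X$. So evaluation $\Map(BC_p,Y)_0\to Y$ on the component of the constant map is an equivalence. Moreover $\Map_*(B,\widehat\Gamma)$ is weakly contractible, because $B\bZ/p^\infty\to B$ is a mod $p$ homology equivalence.

\item (Lannes \cite[\S3]{Lan}.) Let $Z$ be simply connected of finite type. Every homomorphism of unstable algebras $H^*(Z;\bF_p)\to H^*(BC_p;\bF_p)$ is induced by a map $f\colon BC_p\to Z$. If the component $T_fH^*(Z;\bF_p)$ of Lannes' functor has finite type and vanishes in degree one, then it is the cohomology of $\Map(BC_p,\widehat Z)_f$. The functor preserves tensor products. Its components return the given algebra in the case of a finite connected algebra and in the case of $H^*(B;\bF_p)$.

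\item (Zabrodsky's lemma, cf.\ \cite[\S3]{Dwy}.) Let $Z\to Z'$ be a fibration of connected spaces with fiber $Z''$, and suppose that evaluation $\Map(Z'',Y)_0\to Y$ is an equivalence. Then every map $Z\to Y$ that is null-homotopic on $Z''$ factors through $Z'$ up to homotopy.
\end{enumerate}

Suppose that $b_2(X)>0$, so that $H^*(X;\bZ)$ is generated in degree two. We call a fibration $E\to B$ with fiber $X$ \emph{split} if $H^2(E;\bZ)=H_\bZ\oplus\bZ u$ for a subgroup $H_\bZ$ that generates a subring mapping isomorphically to $H^*(X;\bZ)$. In that case $H^*(E;\bZ)\simeq H^*(X;\bZ)[u]$ by the Leray--Hirsch theorem.

\begin{lemma}\label{l:split}
In the situation of Theorem \ref{t:sc}, the bundle $E$ is split.
\end{lemma}
\begin{proof}
Let $\mathcal S\subset H^*(E;\bQ)$ be the subalgebra generated by the subspace $H$ of Theorem \ref{t:main}. It maps onto $H^*(X;\bQ)$, so it generates $H^*(E;\bQ)$ as a $\bQ[u]$-module. This module is free, and the pairing $(x,y)\mapsto\pi_*(xy)$ on it is non-degenerate.

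Suppose that a homogeneous $x\in\mathcal S$ restricts to zero on $X$. Then $\pi_*(xy)=0$ for every homogeneous $y\in\mathcal S$. This is clear if $xy$ has degree at most $4$, and follows from Theorem \ref{t:main} otherwise. Hence $x=0$, and $\mathcal S\simeq H^*(X;\bQ)$.

There is thus a homomorphism $H^*(E;\bQ)=\mathcal S[u]\to\bQ$ that kills $H$ and sends $u$ to $1$. By Lemma \ref{l:integer} it takes integer values on $H^2(E;\bZ)$. So $H_\bZ=H\cap H^2(E;\bZ)$ is a complement to $\bZ u$. The subring it generates maps onto $H^*(X;\bZ)$, and the map is injective because the subring lies in $\mathcal S$.
\end{proof}

Let $[m]\colon B\to B$ be the map with $u\mapsto mu$.

\begin{lemma}\label{l:divide}
For every prime $p$, a split fibration is the pullback along $[p]$ of a split fibration.
\end{lemma}
\begin{proof}
Let $g\colon B\to Y$ classify the split fibration $E$, and let $j\colon BC_p\to B$ be the homotopy fiber of $[p]$. We have
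\[ H^*(E;\bF_p)=H^*(X;\bF_p)\otimes H^*(B;\bF_p) \]
as unstable algebras, since both factors are generated by reductions of integral classes of degree two. By (b) there is a lift $f\colon BC_p\to E$ of $j$, and the evaluation maps
\[ \Map(BC_p,\widehat E)_f\to\widehat E,\qquad \Map(BC_p,\widehat B)_j\to\widehat B \]
are mod $p$ homology equivalences. All four spaces are local for mod $p$ homology, so these maps are equivalences. Passing to fibers, a component of the space of sections of $j^*\widehat E\to BC_p$ is mapped to $\widehat X$ by an equivalence. Evaluating these sections trivializes $j^*\widehat E$.

Thus $g\circ j$ is null-homotopic as a map to $\widehat Y$. It is null-homotopic as a map to $Y$ as well, because $BC_p$ is acyclic away from $p$. By (a) and (c), $g$ factors through $[p]$. So $E$ is the pullback of a fibration $E_1$.

The map $E\to E_1$ has homotopy fiber $BC_p$. By Leray--Hirsch it is injective on integral cohomology, and its image in degree two has index $p$. That image is therefore the kernel of the surjection $H^2(E;\bZ)\to H^2(BC_p;\bZ)$. The elements of $H_\bZ$ are nilpotent, whereas no non-zero element of $H^2(BC_p;\bZ)$ is nilpotent. Hence $H_\bZ\subset H^2(E_1;\bZ)$, and $E_1$ is split.
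\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sc}]
By Lemma \ref{l:split} it suffices to show that the classifying map of every split fibration is null-homotopic on $\CP^N$. We argue by induction on $N$, the case $N=0$ being trivial. By the Puppe sequence, the classes in $[\CP^N,Y]$ that are trivial on $\CP^{N-1}$ form a quotient group $Q$ of $\pi_{2N}(Y)$. Precomposition with $[m]$ acts on $Q$ as multiplication by $m^N$. By the induction hypothesis every split fibration defines an element of $Q$. By Lemma \ref{l:divide} this element is divisible by every positive integer. As $Q$ is finitely generated, the element is zero.
\end{proof}

\begin{remark}
We do not know whether the bundle in Theorem \ref{t:sc} must be smoothly trivial over each $\CP^N$.
\end{remark}

\section{Examples}\label{s:examples}
In this section $X$ is as in Theorem \ref{t:phantom}, and $Y=B\Gamma$ as above. We construct a smooth family over $S^3$ whose underlying fibration has infinite order, and pull it back along phantom maps $B\to S^3$.

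\subsection{Families attached to $(-2)$-spheres}
\begin{lemma}\label{l:sphere}
Let $S\subset X$ be an embedded sphere of square $-2$, with dual class $\delta$. There is a smooth $X$-bundle $E_S\to S^2$ and a linear section $x\mapsto\tilde x$ of $H^2(E_S;\bQ)\to H^2(X;\bQ)$ such that
\[ \int_{E_S}\tilde x\tilde y\tilde z=c\,(\delta\cdot x)(\delta\cdot y)(\delta\cdot z) \]
for some constant $c\neq0$.
\end{lemma}
\begin{proof}
Let $U$ be a closed tubular neighborhood of $S$. Identify $\partial U$ with $SO(3)$, so that rotation of the normal discs acts by right translation through $SO(2)$. Consider the loop of diffeomorphisms of $U$ that rotates the normal discs twice. On $\partial U$ it is given by a contractible loop in $SO(3)$. Using a contraction on a collar, extend it to a loop in $\Diff(X)$ supported in the interior of a larger tubular neighborhood $U'$. Let $E_S$ be the bundle with this clutching function.

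The total space contains $S\times S^2$, with normal Euler class $-2a\pm2b$, where $a$ and $b$ are the generators of $H^2$ of the two factors. Let $\tilde\delta$ be its dual class. Then $\int\tilde\delta^3=\mp8$.

Since $\partial U'$ is a rational homology sphere, each $y$ orthogonal to $\delta$ comes from a unique class in $H^2(X,U';\bQ)$. The bundle is a product outside $U'$, so this class determines a lift $\tilde y$. These lifts satisfy $\tilde y\tilde\delta=0$, and the product of any three of them is zero. The lemma follows by linearity.
\end{proof}

Let $S_1,S_2$ be the two given spheres, with dual classes $\delta_1,\delta_2$. Let $\gamma_1,\gamma_2\in\pi_2(B\Diff_0(X))$ classify $E_{S_1}$ and $E_{S_2}$. Form the Whitehead product
\[ \gamma=[\gamma_1,\gamma_2]\in\pi_3(B\Diff_0(X)). \]
We use the same letters for the images of these classes in $\pi_*(Y)$.

\begin{proposition}\label{p:whitehead}
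The class $\gamma$ has infinite order in $\pi_3(Y)$.
\end{proposition}
\begin{proof}
Suppose that $[m\gamma_1,\gamma_2]=0$ with $m\ne0$. Then there is a fibration $E\to S^2\times S^2$ whose restrictions to the two factors are classified by $m\gamma_1$ and $\gamma_2$. Use complex coefficients, and let $v_1,v_2$ be the degree two generators of the base. Every $x\in H^2(X)$ has a unique lift $\tilde x\in H^2(E)$ that restricts over each factor to the lift given by Lemma \ref{l:sphere}.

The span of $\delta_1,\delta_2$ is non-degenerate, and its orthogonal complement has dimension at least two. Over $\bC$, such a complement contains a pair of vectors with any prescribed Gram matrix. We can therefore choose $x,y\in H^2(X)$ with
\[ x^2=xy=y^2=0,\qquad \delta_1\cdot x=\delta_2\cdot y=1,\qquad \delta_2\cdot x=\delta_1\cdot y=0. \]
Each of $\tilde x^2$, $\tilde x\tilde y$, $\tilde y^2$ restricts to zero on the fiber. Hence each has the form $v_1\tilde z_1+v_2\tilde z_2$ modulo $\bC v_1v_2$. The class $z_k$ is found by restricting to the $k$-th factor and integrating against lifts. Lemma \ref{l:sphere} gives, modulo $\bC v_1v_2$,
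\[ \tilde x^2\equiv c_1v_1\tilde\delta_1,\qquad \tilde x\tilde y\equiv0,\qquad \tilde y^2\equiv c_2v_2\tilde\delta_2, \]
with non-zero constants $c_1,c_2$. Thus $(\tilde x\tilde y)^2=0$, whereas
\[ \int_E\tilde x^2\tilde y^2=c_1c_2\,(\delta_1\cdot\delta_2)\ne0. \]
This is a contradiction.
\end{proof}

\subsection{Phantom actions}
We regard $S^3$ as the subspace $\Sigma\CP^1$ of $\Sigma\CP^N$. Let $I_N\subset\pi_3(Y)$ be the subgroup of classes that extend over $\Sigma\CP^N$.

\begin{lemma}\label{l:extend}
No non-zero multiple of $\gamma$ lies in $I_N$ for all $N$.
\end{lemma}
\begin{proof}
Otherwise, by adjunction and Proposition \ref{p:whitehead}, some $\omega\in\pi_2(\Gamma)$ of infinite order extends to a map $\CP^N\to\Gamma$ for every $N$. Fix a prime $p$. The group $[\CP^N,\widehat\Gamma]_*$ is the pro-$p$ completion of the finitely generated nilpotent group $[\CP^N,\Gamma]_*$ (cf.\ \cite[Chapters V, VI]{BK}). The extensions of $\omega$ thus form an inverse system of non-empty compact sets. A point of the inverse limit gives a map $B\to\widehat\Gamma$ that extends $\omega$. This map is null-homotopic by (a) in Section \ref{s:fibration}. So $\omega$ vanishes in $\pi_2(\Gamma)\otimes\bZ_p$, which is impossible.
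\end{proof}

\begin{proof}[Proof of Theorem \ref{t:phantom}]
For a pointed space $Z$, the pointed homotopy classes of maps $B\to Z$ that are null-homotopic on every $\CP^N$ are in natural bijection with $\limone[\Sigma\CP^N,Z]_*$ \cite[IX.3]{BK}.

Let $J_N\subset\pi_3(S^3)=\bZ$ be the subgroup of classes that extend over $\Sigma\CP^N$. It is non-zero. Indeed the obstructions to extending lie in the finite groups $\pi_{2k}(S^3)$, and each can be killed by composing with a power map of the group $S^3$. Composition with $\gamma$ and restriction to $\Sigma\CP^1$ give a commutative diagram
\[
\begin{array}{ccc}
\limone[\Sigma\CP^N,S^3]_* & \longrightarrow & \limone[\Sigma\CP^N,Y]_*\\[2pt]
\downarrow & & \downarrow\\[2pt]
\big(\varprojlim\bZ/J_N\big)\big/\bZ & \longrightarrow & \big(\varprojlim\pi_3(Y)/I_N\big)\big/\pi_3(Y),
\end{array}
\]
whose bottom row is the map $\limone J_N\to\limone I_N$. The left vertical map is surjective, because it is induced by a surjection of towers.

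The image of the compact group $\varprojlim\bZ/J_N$ in $\varprojlim\pi_3(Y)/I_N$ is a compact Hausdorff group. It is infinite by Lemma \ref{l:extend}, and hence uncountable. Since $\pi_3(Y)$ is countable, the bottom map has uncountable image. So does the top map.

We have shown that the composites
\[ B\xrightarrow{\ \phi\ }S^3\xrightarrow{\ \gamma\ }B\Diff_0(X), \]
with $\phi$ null-homotopic on every $\CP^N$, fall into uncountably many homotopy classes of maps to $Y$. The corresponding bundles are smoothly trivial over every $\CP^N$. Two of them are fiber homotopy equivalent only if their classes differ by the action of the group of homotopy classes of self-equivalences of $X$. This group is countable, so the theorem follows.
\end{proof}

\begin{example}
Theorem \ref{t:phantom} applies to the elliptic surfaces $E(2n)$, $n\ge1$, which contain the negative $E_8$ plumbing, and to their connected sums with copies of $S^2\times S^2$. The K3 surface is $E(2)$. These manifolds are spin and have signature $-16n$. Each of them therefore has no non-trivial smooth circle action, but has uncountably many homotopy coherent ones, all of which are fiber homotopy trivial over every $\CP^N$.
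\end{example}

\end{document}
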